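# The optimal rate in the invariance principle for polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a multilinear polynomial of degree $d\ge2$ and variance one, with all influences at most $\delta^2$. We show that replacing independent standardized inputs with uniformly bounded moments by Gaussian inputs changes the law of $f$ by $O(\delta^{1/d})$ in Kolmogorov distance. Under Doeblin's condition the same bound holds in total variation, with no non-degeneracy assumption on the coefficients. Both bounds are sharp up to the constant. We also show that the two values of $f$ can be coupled to within $\delta^{1-\varepsilon}$ with overwhelming probability, in every degree and for vector-valued polynomials.

## 1. Introduction

Fix numbers $M_p<\infty$, $p\ge1$. An *input* is a sequence $X=(X_1,\dots,X_n)$ of independent random vectors in $\mathbb R^k$ with mean zero, identity covariance and $\|X_i\|_p\le M_p$ for all $p$. The standard Gaussian input is denoted by $G$. A multilinear polynomial of degree at most $d$ with values in $\mathbb R^m$ has the form
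$$f(x)=\sum_{|S|\le d}f_S\Big(\bigotimes_{i\in S}x_i\Big),\qquad \operatorname{Var}f=\sum_{S\ne\emptyset}|f_S|^2,\qquad \operatorname{Inf}_if=\sum_{S\ni i}|f_S|^2 .$$
Here $|\cdot|$ is the Euclidean or Hilbert–Schmidt norm. A scalar input satisfies *Doeblin's condition* with parameters $\varepsilon_0,r_0>0$ if, for every $i$, we have $\mathbb P(X_i\in dy)\ge\varepsilon_0\,dy$ on some interval $[z_i-r_0,z_i+r_0]$.

The invariance principle says that $f(X)$ and $f(G)$ are close in law when $\operatorname{Var}f=1$ and $\max_i\operatorname{Inf}_if\le\delta^2$ is small. The law of $f(G)$ need not be close to a Gaussian law. We determine the size of the error.

### Previous results

*Kolmogorov distance.* For $d=1$ the Berry–Esseen theorem gives the optimal bound $O(\delta)$. Götze and Tikhomirov [GT] obtained optimal bounds for quadratic forms in i.i.d. variables. In general degree, Mossel, O'Donnell and Oleszkiewicz [MOO] proved the bound $O(\delta^{1/(3d+1)})$. Their method gives $O(\delta^{2/(4d+1)})$ when the third moments vanish [O, Ch. 11]. Kane [K] obtained better bounds under a stronger regularity hypothesis than low influences.

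*Total variation.* Nourdin and Poly [NP] proved a qualitative result. Under Doeblin's condition, Bally and Caramellino obtained the rate $\delta^{1/(4+3p_*d)}$, with a universal $p_*\ge1$ [BC1], and then $\delta^{1/(6d+1)-\varepsilon}$ [BC2]. The estimates of Kosov and Zhukova [KZ] give $\delta^{1/(3d+1)}$. These bounds require one homogeneous component of $f$ to be bounded below and the higher components to be absent or small.

*Wasserstein distance.* Lindeberg's method gives $W_1=O(\delta^{1/3})$, or $O(\delta^{1/2})$ when the third moments vanish [O, Ch. 11].

### New results

**Theorem A (sharp rate).** Let $k=m=1$ and $d\ge2$. Let $f$ be multilinear of degree at most $d$, with $\operatorname{Var}f=1$ and $\max_i\operatorname{Inf}_if\le\delta^2$. For every input $X$,
$$d_{\rm Kol}(f(X),f(G))\le C\delta^{1/d},$$
where $C$ depends only on $d$ and $(M_p)$. If $X$ satisfies Doeblin's condition, then
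$$d_{\rm TV}(f(X),f(G))\le C\delta^{1/d},$$
where $C$ also depends on $\varepsilon_0,r_0$.

Section 5 shows that this rate cannot be improved for i.i.d. inputs with *any* fixed non-Gaussian law.

**Theorem B (strong invariance principle).** Let $d,k,m\ge1$ and $\varepsilon,A>0$. Let $f$ be multilinear of degree at most $d$, with $\operatorname{Var}f\le1$ and $\max_i\operatorname{Inf}_if\le\delta^2\le1$. Every input $X$ can be coupled with $G$ so that
$$\mathbb P\big(|f(X)-f(G)|>\delta^{1-\varepsilon}\big)\le C\delta^A,$$
where $C$ depends only on $d,k,m,\varepsilon,A$ and $(M_p)$. In particular, $W_p(f(X),f(G))=O(\delta^{1-\varepsilon})$ for every $p<\infty$.

The exponent $1$ is optimal already for linear forms in random signs.

Here are three immediate consequences for scalar polynomials of variance one.

1. The Carbery–Wright inequality extends, with the optimal error, to all inputs, including random signs: $\mathbb P(|f(X)-u|\le s)\le C(s+\delta)^{1/d}$.
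2. If $f(G)$ has density at most $B$, then $d_{\rm Kol}(f(X),f(G))\le C(1+B)\delta^{1-\varepsilon}$. This exponent does not depend on the degree.
3. In the notation of [BC1], for $N\ge2$ and after rescaling,
$$d_{\rm TV}\big(S_N(c,Z),S_N(c,\overline Z)\big)\le C\big(\overline\delta_N(c)/\|c\|_N\big)^{1/N}.$$
No condition on the top-degree coefficients is needed. Infinite series are covered by truncation and lower semicontinuity.

Our constants are not explicit in $d$, unlike those of [MOO]. As in [BC1, BC2], we assume bounded moments of all orders. With only three moments, Lindeberg-type exponents can be nearly optimal for polynomial statistics [HAO].

### Method

Lindeberg's method produces terms such as $\sum_i(\partial_if)^3g'''(f)$. We integrate by parts twice before estimating them. The usual way to do this divides by $|\nabla f|^2$, which may be small. Instead we construct a *polynomial* matrix, of bounded degree and small rank, that almost fixes $\nabla f$ (Section 2). This gives Theorem B (Section 3), and hence the rate $\delta^{1/d-\varepsilon}$.

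To remove $\varepsilon$, we show that it can matter only when $f$ is close to the $d$-th power of an affine function. We then apply Theorem B again near the hyperplane on which that function vanishes (Section 4).

### Standard tools

We write $\lesssim$ for an inequality up to a constant depending only on the fixed parameters, and $\|\cdot\|$ for the $L^2$ norm.

**(T1) Moments.** Consider independent centered vectors of bounded dimension with bounded moments. A Hilbert-valued multilinear polynomial $g$ of bounded degree in these vectors satisfies $\|g\|_p\lesssim_p(\sum_S|g_S|^2)^{1/2}$ [BC2, Lemma 2.1]. On the cube and in Gaussian space, hypercontractivity gives $\|g\|_p\lesssim_p\|g\|$ for all Hilbert-valued polynomials of bounded degree. In particular, $\|uv\|\lesssim\|u\|\|v\|$ for such polynomials.

**(T2) Carbery–Wright [CW].** For a nonzero polynomial $g$ of degree at most $d$, we have $\mathbb P(|g(G)|\le s\|g\|)\lesssim s^{1/d}$. This includes vector-valued $g$, by considering $|g|^2$.

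**(T3) Strong anticoncentration [K, §2.4].** For a tensor-valued polynomial $g$ of bounded degree and $0<s<1/2$,
$$\mathbb P(|g(G)|<s|\nabla g(G)|)\lesssim s\log(1/s).$$

**(T4) Distribution functions in bounded dimension.** Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^2$. Let $p,q$ be functions on $[-V,V]\times\mathbb T$ that are polynomials of degree at most $d$ in the first variable and trigonometric polynomials of degree at most $d$ on $\mathbb T$. Put $H(u)=\operatorname{vol}\{p\le u\}-\operatorname{vol}\{q\le u\}$. Then, for every open interval $J$,
$$|dH|(J)\le C(d)\sup_J|H|.$$
Indeed, by [CLR], $H(u)$ is definable in $\mathbb R_{\rm an,exp}$ as a function of $u$, $V$ and the coefficients. That structure is o-minimal [DM], so $H$ has a uniformly bounded number of intervals of monotonicity. The statement also applies to functions on $\mathbb T$ alone.

## 2. Polynomial projections

In this section polynomials are defined on $\{\pm1\}^N$ with the uniform measure.

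**Lemma 2.1.** Let $d,m\ge1$ and $\theta>0$. There are constants $C,D$, depending only on $d,m,\theta$, with the following property. Let $K\ge2$, and let $B^1,\dots,B^m$ be $\mathbb R^N$-valued polynomials of degree at most $d$ with $\|B^l\|\le K^2$. Then there are an $N\times N$ matrix-valued polynomial $P$ of degree at most $D$ and numbers $\pi_a\ge0$ such that
$$\|P_{ab}\|\le\pi_a\pi_b,\qquad \sum_a\pi_a^2\le CK^\theta,\qquad \|B^l-PB^l\|\le CK^{-2}.$$

The proof is a regularization procedure in the spirit of Kane [K] and De–Servedio [DS]. To keep the bounds polynomial, we regularize each degree only relative to the lower degrees, as Lampert and Ziegler [LZ] do in an algebraic setting.

**Proof.** Let $\kappa>0$ be small. Call a quantity *negligible* if it is $O(\kappa^A)$ for every $A$, with constants depending only on $A,d,m$. Define, by downward induction on $j$,
$$\gamma_{j,j}=0,\qquad \gamma_{j,k}=n_k(\gamma_{j,k-1}+2)\quad(j<k\le d),$$
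$$m_j=m+\gamma_{j,d},\qquad n_j=\lceil\kappa^{-4}m_j^3\rceil .$$
Then $m_0\ge\dots\ge m_d$ and $\sum_jm_j\le\kappa^{-C_1}$ for some $C_1=C_1(d)$.

*Step 1: regular systems.* Let $\mathcal H_k$ be the space of $\mathbb R^N$-valued homogeneous multilinear polynomials of degree $k$. For $R\in\mathcal H_k$ and $V\in\mathcal H_j$ with $j<k$, let $[R,V]$ be the degree $k-j$ part of the scalar polynomial $\langle R,V\rangle$. Put
$$\alpha(R)=\sup\{\|[R,V]\|:\ j<k,\ V\in\mathcal H_j,\ \|V\|=1\},$$
with $\alpha=0$ on $\mathcal H_0$.

If $R'\in\mathcal H_{k'}$ and $r<k$, then
$$\big\|\text{degree }(k+k'-2r)\text{ part of }\langle R,R'\rangle\big\|\lesssim\alpha(R)\|R'\|.\tag{2.1}$$
To see this, write that part as
$$\sum_{U\cap U'=\emptyset}x^{U\cup U'}\sum_{\substack{|T|=r\\T\cap(U\cup U')=\emptyset}}\langle R_{T\cup U},R'_{T\cup U'}\rangle .$$
The inner sum is the coefficient of $x^U$ in $[R,V_{U'}]$, where $V_{U'}=\sum_{T\cap U'=\emptyset}R'_{T\cup U'}x^T\in\mathcal H_r$. We have $\sum_{U'}\|V_{U'}\|^2\lesssim\|R'\|^2$, and each monomial arises from boundedly many pairs $(U,U')$. This proves (2.1).

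A *system of height $k$* is a family of subspaces $\mathcal U_j\subset\mathcal H_j$, $0\le j\le k$. It is *regular* if $\dim\mathcal U_j\le m_j$ and every unit vector $R\in\mathcal U_j$ satisfies:

- (i) $\alpha(R)\le\kappa/m_j$;
- (ii) $\sum_V\|[R,V]\|^2\le(\kappa/m_j)^2$ for each $i<j$, where $V$ runs over an orthonormal basis of $\mathcal U_i$.

Given a regular system, choose orthonormal bases of its subspaces. Let $\mathbf V(x)$ be the matrix whose columns are their values at $x$, and put $\Gamma=\mathbf V^{\mathsf T}\mathbf V$. Then
$$\big\|\,|\Gamma-I|\,\big\|_p\lesssim_p\kappa.\tag{2.2}$$
Indeed, by (2.1), each entry of the $j$-th diagonal block of $\Gamma-I$ has norm $\lesssim\kappa/m_j$. Now consider the block $(i,j)$ with $i<j$, which has at most $m_i^2$ entries. The parts with $r<i$ have norm $\lesssim\kappa/m_i$, by (i) in degree $i$. The parts with $r=i$ have total squared norm at most $\kappa^2$, by (ii). This proves (2.2) for $p=2$, and (T1) gives all $p$.

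*Step 2: capturing.* For any system, let $\Pi(x)$ be the orthogonal projection onto the span of the values of its elements at $x$. The system *captures* a polynomial $u$ of degree at most $d$ if $\|u-\Pi u\|$ is at most a negligible multiple of $\|u\|$.

Suppose that a system with projection $\Pi'$ captures every element of a regular system with projection $\Pi$. By (2.2), $\Gamma\ge I/2$ outside an event of negligible probability. Where this holds,
$$\|(I-\Pi')\Pi\|_{\rm op}^2\le2|(I-\Pi')\mathbf V|^2.$$
The left side never exceeds $1$, so all its moments are negligible. Also
$$|(I-\Pi')u|\le|(I-\Pi)u|+\|(I-\Pi')\Pi\|_{\rm op}|u|.$$
Thus the new system captures everything that the old one captures. The errors add, so this remains true along a chain of $\kappa^{-O(1)}$ regular systems.

*Step 3: regularization.* We prove the following claim by induction on $k$.

> If a system of height $k$ satisfies $\dim\mathcal U_j+\gamma_{j,k}\le m_j$ for all $j\le k$, then all its elements are captured by a regular system $(\mathcal U'_j)$ of height $k$ with $\dim\mathcal U_j'\le\dim\mathcal U_j+\gamma_{j,k}$.

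The case $k=0$ is trivial. For $k\ge1$, first apply the induction hypothesis to the lower degrees. This gives a regular system $\mathcal V$ of height $k-1$. Let $T:\mathcal U_k\to\mathcal H_k$ be the inclusion, and put $\eta=e^{-1/\kappa}$. Repeat the following step.

Let $\mathcal U'_k$ be the span of the left singular vectors of $T$ with singular value at least $\eta$. If $(\mathcal V,\mathcal U'_k)$ is regular, stop. Otherwise some unit vector $R\in\mathcal U_k'$ violates (i) or (ii). In both cases there are $j<k$ and orthonormal $V_1,\dots,V_l\in\mathcal H_j$ such that
$$a_i=[R,V_i],\qquad s^2:=\sum_i\|a_i\|^2>(\kappa/m_k)^2 .$$
Here either $l=1$ or the $V_i$ form a basis of $\mathcal V_j$.

Put $Z=\sum_ia_iV_i$, with homogeneous parts $Z_0,\dots,Z_k$. Then $\mathbb E\langle R,Z\rangle=s^2$, and $\|Z\|\lesssim s$ by (T1) and (2.2). Hence $z=Z_k/\|Z_k\|$ satisfies
$$\mathbb E\langle R,z\rangle\gtrsim\kappa/m_k.\tag{2.3}$$
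Add $Z_0,\dots,Z_{k-1}$ and the $V_i$ to $\mathcal V$. This increases each dimension by at most two. Regularize the resulting system by induction and call it $\mathcal V$ again. It captures $z$, by Hölder's inequality, interpolation and $\|Z_k\|\ge s^2$. Finally, replace $T$ by $(I-z\otimes z)T$.

This replacement multiplies $\det(T^*T+\eta^2I)$ by
$$1-\big\langle z,TT^*(TT^*+\eta^2I)^{-1}z\big\rangle_{L^2}\le1-c(\kappa/m_k)^2,$$
by (2.3) and the definition of $\mathcal U_k'$. The determinant stays between $\eta^{2m_k}$ and $2^{m_k}$. So there are at most $O(m_k^3\kappa^{-3})\le n_k-1$ steps.

The dimension in degree $j<k$ therefore grows by at most $n_k(\gamma_{j,k-1}+2)=\gamma_{j,k}$. This also justifies every use of the induction hypothesis.

By Step 2, the final $\mathcal V$ captures the original lower-degree spaces and all the vectors $z$. For a unit vector $u\in\mathcal U_k$, the difference $u-Tu$ is a combination of these vectors with coefficients bounded by $1$. Moreover, $Tu$ is within $\eta$ of $\mathcal U_k'$. The claim follows.

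*Step 4: the matrix $P$.* Apply the claim to the spaces spanned by the homogeneous parts of the $B^l$. For the resulting regular system, put
$$P=I-(I-\mathbf V\mathbf V^{\mathsf T})^J=\mathbf V\sum_{r<J}(I-\Gamma)^r\,\mathbf V^{\mathsf T}.$$
Since $\|\Pi-P\|_{\rm op}\le|I-\Gamma|^J$, we have $\|B^l-PB^l\|\lesssim_J\kappa^JK^2$. If $\mathbf V_a$ is the $a$-th row of $\mathbf V$, then $\|P_{ab}\|\lesssim_J\|\mathbf V_a\|\|\mathbf V_b\|$, and $\sum_a\|\mathbf V_a\|^2\le\kappa^{-C_1}$.

Take $\kappa=K^{-\theta/C_1}$ and $J=\lceil4C_1/\theta\rceil$. This proves the lemma for large $K$. For bounded $K$, take $P=0$. ∎

## 3. Proof of Theorem B

Put $K=1/\delta$ and $F=f/\delta$. Then $\operatorname{Inf}_iF\le1$ and $\sum_i\operatorname{Inf}_iF\le dK^2$. We may assume that $\varepsilon<1$ and that $K$ is large.

Fix an integer $R\ge3$ with $\varepsilon R\ge A+5$, and then a small $\theta>0$. In this section $u\preccurlyeq v$ means $u\le CK^{C_0\theta}v$, where $C$ may depend on $\theta$ but $C_0$ does not. We choose $\theta$ so that $C_0\theta<\varepsilon/4$ in every occurrence.

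A *test function* is a smooth $g:\mathbb R^m\to\mathbb R$ with $\|\nabla^jg\|_\infty\lesssim_jK^{-\varepsilon j}$ for all $j\ge0$.

### 3.1. Integration by parts on the cube

Let $\sigma_j$ flip the $j$-th coordinate of $x\in\{\pm1\}^N$. The discrete derivative and its adjoint are
$$D_ju=\tfrac12x_j(u-u\circ\sigma_j),\qquad D^*V=\tfrac12\sum_jx_j(V_j+V_j\circ\sigma_j).$$
For polynomials of bounded degree, $\sum_j\|D_ju\|^2\lesssim\|u\|^2$ and $\|D^*V\|^2\lesssim\|V\|^2:=\sum_j\|V_j\|^2$. Direct calculation gives
$$\begin{aligned}D^*(uV)&=uD^*V-\sum_j(V_j\circ\sigma_j)D_ju,\\ D_j(uv)&=uD_jv+vD_ju-2x_jD_ju\,D_jv.\end{aligned}\tag{3.1}$$

In this subsection, $F:\{\pm1\}^N\to\mathbb R^m$ is any polynomial of bounded degree such that
$$\max_j\|D_jF\|\le K^\theta,\qquad\sum_j\|D_jF\|^2\le K^{2+\theta}.\tag{3.2}$$

A *symbol* is a polynomial $W=\sum_\alpha W_\alpha(x)t^\alpha$ of bounded degree in $x$ and $t\in\mathbb R^m$. Set
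$$\|W\|^2=\sum_\alpha\|W_\alpha\|^2,\qquad W[g]=\sum_\alpha\mathbb E_x\big[W_\alpha\,(\partial^\alpha g)(F)\big].$$
Write $W\equiv W'$ if $|W[g]-W'[g]|\lesssim K^{-A}$ for all test functions $g$. Put $\ell_j=t\cdot D_jF$.

Let $\beta(z)=\sum_{r\le R}b_rz^r$ be the Taylor polynomial of $z/(1-e^{-z})$. Put $\beta_j=\beta(2x_j\ell_j)$, so that $\|\beta_j\|\preccurlyeq1$. For symbols $V_j$ with $\|V\|\le K^3$, we claim that
$$\sum_jV_j\ell_j\equiv D^*\big((V_j\beta_j)_j\big),\qquad\big\|D^*\big((V_j\beta_j)_j\big)\big\|\preccurlyeq\|V\|.\tag{3.3}$$

The norm bound is clear. For the identity, Taylor's formula gives
$$\phi'(0)=\sum_{r\le R}b_r\big(\phi^{(r)}(0)-\phi^{(r)}(-1)\big)+O(\|\phi^{(R+2)}\|_\infty).$$
Applied to $\phi(z)=g(F+2zx_jD_jF)$, this reads
$$D_jF\cdot\nabla g(F)=\sum_\alpha(\beta_j)_\alpha\,D_j\big[(\partial^\alpha g)(F)\big]+O\big(K^{-\varepsilon R}|D_jF|^{R+2}\big).$$
The same holds with $g$ replaced by its derivatives. Multiply by the corresponding coefficients of $V_j$, sum, and take adjoints. The total error is $\preccurlyeq K^{1-\varepsilon R}\|V\|$, which proves (3.3).

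**Lemma 3.1.** Let $i\mapsto a_i$, $i\mapsto b_i$ and $i\mapsto c_i$ be injective maps into $\{1,\dots,N\}$, and let $w_i$ be symbols with $\|w_i\|\preccurlyeq1$. Then
$$\sum_iw_i\ell_{a_i}\ell_{b_i}\ell_{c_i}\equiv W$$
for a symbol $W$ that vanishes at $t=0$ and satisfies $\|W\|\preccurlyeq1$.

**Proof.** Apply Lemma 2.1 to the discrete gradients of the $m$ components of $F$. Put $u_i=\ell_{b_i}\ell_{c_i}$, so that $\sum_i\|u_i\|^2\preccurlyeq K^2$. Replacing $\ell_{a_i}$ by $\sum_jP_{a_ij}\ell_j$ changes the sum by a symbol of norm $\preccurlyeq K\cdot K^{-2}$.

By (3.3), the new sum is equivalent to
$$\sum_iD^*(u_iV^i),\qquad V^i_j=w_iP_{a_ij}\beta_j,\qquad\|V_j^i\|\preccurlyeq\pi_{a_i}\pi_j .$$
Write $\widetilde V^i_j=V^i_j\circ\sigma_j$. By (3.1), this expression equals
$$\sum_i\ell_{b_i}U_i-\sum_i\ell_{c_i}U_i'+2\sum_{i,j}x_j\widetilde V^i_j\,D_j\ell_{b_i}\,D_j\ell_{c_i},$$
where
$$U_i=\ell_{c_i}D^*V^i-\sum_j\widetilde V^i_jD_j\ell_{c_i},\qquad U_i'=\sum_j\widetilde V^i_jD_j\ell_{b_i}.$$

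For every index $b$ we have $\sum_j\|D_j\ell_b\|^2\lesssim\|\ell_b\|^2\preccurlyeq1$. Also $\sum_j\pi_j^2\preccurlyeq1$. Hence $\|U_i\|+\|U_i'\|\preccurlyeq\pi_{a_i}$. A second application of (3.3) replaces each of the first two sums by a symbol of norm $\preccurlyeq1$.

The norm of the third sum is
$$\preccurlyeq\sum_{i,j}(\pi_{a_i}^2+\pi_j^2)\big(\|D_j\ell_{b_i}\|^2+\|D_j\ell_{c_i}\|^2\big)\preccurlyeq1.$$
For the terms containing $\pi_j^2$, we summed first over $i$ and used $D_j\ell_b=D_b\ell_j$. All the symbols obtained vanish at $t=0$. ∎

### 3.2. Reduction to the cube

For $s\in[0,1]$, let $Z=Z^s$ have independent coordinates with laws $(1-s)\mathcal L(X_i)+s\mathcal L(G_i)$. Let $B_i=\partial_iF(Z)$, an $m\times k$ matrix that does not depend on $Z_i$. Take $X$ and $G$ independent of $Z$. For a fixed test function $g$,
$$\frac d{ds}\mathbb Eg(F(Z))=\sum_i\mathbb E\big[g(F(Z)+B_i(G_i-Z_i))-g(F(Z)+B_i(X_i-Z_i))\big].$$

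Put $T_{i,r}(z)=\mathbb E(G_i-z)^{\otimes r}-\mathbb E(X_i-z)^{\otimes r}$. This vanishes for $r\le2$. By Taylor's formula and (T1), the derivative equals
$$\sum_{r=3}^R\frac1{r!}\sum_i\mathbb E\,\nabla^rg(F(Z))\big[B_i^{\otimes r}T_{i,r}(Z_i)\big]+O(K^{-A}).\tag{3.4}$$

For each $i$, take $2^k$ independent copies of $Z_i$, indexed by $\{\pm1\}^k$. Call the whole collection $\omega$. For $x\in(\{\pm1\}^k)^n$, let $Z_i(x)$ be the copy selected by the $i$-th block of $x$. For fixed $x$, $Z(x)$ has the law of $Z$. For fixed $\omega$, $F(Z(x))$ is a polynomial of degree at most $kd$ on the cube. Thus the main term of (3.4) is the $\omega$-average of a symbol applied to $g$.

Call $i$ *small* if $\operatorname{Inf}_iF<K^{-4}$. The part of the symbol coming from small indices has norm with bounded moments in $\omega$, because $\sum_{i\text{ small}}(\operatorname{Inf}_iF)^{3/2}\le d$. There are at most $dK^6$ other indices.

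For each of these, let $N_i$ be the $k\times k$ matrix with columns $D_{(i,l)}Z_i$, $1\le l\le k$. Up to signs, its columns are half the differences between $Z_i$ and $k$ independent copies. Therefore
$$\mathbb E[(\det N_i)^2\mid Z_i=z]=4^{-k}k!\det(I+zz^{\mathsf T})\ge4^{-k}.$$
It follows that $q_i(z)=\mathbb E[(\det N_i)^4\mid Z_i=z]\ge16^{-k}$.

Insert the factor $(\det N_i)^4/q_i(Z_i)$ into the $i$-th term of (3.4). This does not change its expectation. Now use
$$(\det N_i)B_i=\big(D_{(i,1)}F,\dots,D_{(i,k)}F\big)\operatorname{adj}(N_i)$$
in three of the factors $B_i$. The non-small part of the symbol becomes a bounded number of sums
$$\sum_iw_i\,\ell_{(i,l_1)}\ell_{(i,l_2)}\ell_{(i,l_3)},$$
where each $\|w_i\|$ has bounded moments in $\omega$.

We also have $\sum_j\mathbb E_\omega\|D_jF\|^p\lesssim_pK^2$ for $p\ge2$, and $\sum_j\|D_jF\|^2$ has $L^p(\omega)$ norm $\lesssim_pK^2$. By Markov's inequality, outside an event of probability smaller than every power of $1/K$, the following hold:

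- the bounds (3.2);
- $\|w_i\|\le K^\theta$ for all non-small $i$;
- the small part has norm at most $K^\theta$.

The exceptional event contributes $O(K^{-A})$, by Cauchy–Schwarz. For every other $\omega$, Lemma 3.1 replaces the whole symbol by a symbol $W$ that vanishes at $t=0$ and has $\|W\|\lesssim K^{\varepsilon/4}$. By (T1), its coefficients are at most $K^{\varepsilon/2}$ in absolute value, outside a subset of the cube whose measure is smaller than every power of $1/K$. Hence, for some bounded $R'$,
$$\Big|\frac d{ds}\mathbb Eg(F(Z^s))\Big|\lesssim K^{\varepsilon/2}\sum_{j=1}^{R'}\mathbb E|\nabla^jg(F(Z^s))|+K^{-A}.\tag{3.5}$$

### 3.3. The coupling

Let $E\subset\mathbb R^m$ be closed and nonempty. Mollifying the distance function gives $\psi$ with
$$|\psi-K^{-\varepsilon}\operatorname{dist}(\cdot,E)|\le1,\qquad|\nabla^j\psi|\lesssim_jK^{-\varepsilon j}\quad(j\ge1).$$
Let $S(u)=(1+e^{-u})^{-1}$ and $g_s=S(s+A\log K-\psi)$. Since $|S^{(j)}|\lesssim_jS'$, we have $|\nabla^jg_s|\lesssim_jK^{-\varepsilon j}\partial_sg_s$ for $j\ge1$. For large $K$, (3.5) therefore gives
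$$\frac d{ds}\mathbb Eg_s(F(Z^s))\ge-CK^{-A}.$$

Now $g_0\ge1-eK^{-A}$ on $E$, while $g_1\le K^{-A}$ at distance greater than $K^{2\varepsilon}$ from $E$. Thus
$$\mathbb P(F(X)\in E)\le\mathbb P\big(\operatorname{dist}(F(G),E)\le K^{2\varepsilon}\big)+CK^{-A}.$$
Strassen's theorem [S] gives a coupling with $\mathbb P(|F(X)-F(G)|>K^{2\varepsilon})\le CK^{-A}$. It extends to a coupling of $X$ and $G$ by conditioning. Rename $\varepsilon$. The Wasserstein bound follows from (T1) and Hölder's inequality, on taking $A$ large. ∎

We will also use the rescaled form. If $\operatorname{Var}f\le\sigma^2$ and $\max_i\operatorname{Inf}_if\le\iota^2\le\sigma^2$, then
$$W_p(f(X),f(G))\lesssim_{p,\varepsilon}\iota(\sigma/\iota)^\varepsilon.\tag{3.6}$$

## 4. Proof of Theorem A

Put $\lambda=\delta^{1/d}$. We treat the Kolmogorov case (K) and the total variation case (TV) together. For an open set $J\subset\mathbb R$, define
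$$\Delta(J)=\begin{cases}\sup_{u\in J}|\mathbb P(f(X)\le u)-\mathbb P(f(G)\le u)|&\text{in case (K)},\\ |\mathcal L(f(X))-\mathcal L(f(G))|(J)&\text{in case (TV)}.\end{cases}$$

Suppose the theorem fails. Then there is a sequence of examples, with the same fixed parameters, along which $\Delta(\mathbb R)/\lambda\to\infty$. Necessarily $\delta\to0$. All estimates below hold sufficiently far along this sequence.

For numbers, write $x\prec y$ if, for every $\varepsilon>0$, eventually $|x|\le\delta^{-\varepsilon}y$. For a random variable, $U\prec y$ means $\|U\|_p\prec y$ for every $p$. In that case there is a deterministic $y'\prec y$ with $\mathbb P(|U|>y')\le\delta$.

### Step 0. Rotations

We combine the splitting used in [NP, BC1] with a rotation argument in the spirit of [K]. In case (TV), Doeblin's condition lets us write
$$X_i=A_i+\chi_i\operatorname{Re}(\zeta_i^1+\zeta_i^2).$$
Here $\chi_i$ is Bernoulli with a fixed small parameter, and $A_i=z_i$ when $\chi_i=1$. The variables $\zeta_i^1,\zeta_i^2$ are uniform in the complex disc of radius $r_0/2$, independent of each other and of $(A_i,\chi_i)$. The vector $\xi_i=(A_i,\chi_i\zeta_i^1,\chi_i\zeta_i^2)\in\mathbb R^5$ is centered with covariance $\operatorname{diag}(1-2\nu,\nu,\nu,\nu,\nu)$, for a fixed $\nu\in(0,1/8]$.

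For $\theta\in\mathbb T$, define $X_\theta$ by rotating every $\zeta^j_i$ through the angle $\theta_j$. Then $X_\theta$ has the law of $X$. Replacing the $\xi_i$ by Gaussian vectors with the same covariance defines $G_\theta$. In case (K) we define only $G_\theta$, taking $\nu=1/8$. We write $\mathbb P_\theta$ for normalized Haar measure on $\mathbb T$.

For a multilinear $g$, the Fourier coefficients of $\theta\mapsto g(X_\theta)$ form a multilinear polynomial in the normalized $\xi_i$. It has the same variance and influences as $g$. So Theorem B and (3.6) couple the whole functions $g(X_\theta)$ and $g(G_\theta)$ in $C^1(\mathbb T)$.

**Lemma 4.1.** Let $g$ be a polynomial of degree at most $d$ such that $g(G)$ has standard deviation $\sigma>0$. Then
$$\mathbb E\sup_u\mathbb P_\theta(|g(G_\theta)-u|\le s)\lesssim(s/\sigma)^{1/(2d)}.$$
If $e$ is a unit vector with $\partial_eg=0$, and $L(x)=\langle e,x\rangle-a$, then
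$$\mathbb E\sup_u\mathbb P_\theta\big(|g(G_\theta)-u|\le s,\ |L(G_\theta)|\le l\big)\lesssim l\,(s/\sigma)^{1/(2d)}.$$

**Proof.** The correlation $\varrho$ of $G_\theta$ and $G_{\theta'}$ lies in $[1/2,1]$ and satisfies $1-\varrho\asymp|\theta-\theta'|^2$. The Hermite expansion gives $\|g(G_\theta)-g(G_{\theta'})\|\gtrsim\sigma|\theta-\theta'|$.

In the second statement, the pair $(L(G_\theta),L(G_{\theta'}))$ is independent of this difference and has density $\lesssim|\theta-\theta'|^{-1}$. By Jensen's inequality and (T2), the square of the left side is at most
$$\iint\mathbb P\big(|g(G_\theta)-g(G_{\theta'})|\le2s,\ |L(G_\theta)|\le l,\ |L(G_{\theta'})|\le l\big)\lesssim l^2\Big(\frac s\sigma\Big)^{1/d}\iint|\theta-\theta'|^{-1-1/d}.$$
The last integral is finite because $d\ge2$. The first statement is proved in the same way, omitting $L$. ∎

### Step 1. Only points with small gradient matter

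Put $q(\theta)=f(G_\theta)$. Apply Theorem B with $\varepsilon$ tending slowly to zero, together with (T4) in case (TV). This gives $r$ with $\delta\le r\prec\delta$ such that, whenever $J$ is a union of at most two open intervals,
$$\Delta(J)\lesssim\delta+\mathbb E\sup_{u\in J}\mathbb P_\theta(|q-u|\le r).$$

Every trigonometric polynomial $q$ of bounded degree has boundedly many intervals of monotonicity on each coordinate circle. Hence
$$\mathbb P_\theta(|q-u|\le s,\ |\nabla q|\ge\eta)\lesssim s/\eta.\tag{4.1}$$

Given $G_\theta$, the vector $\nabla q(\theta)$ is Gaussian in $\mathbb R^2$ with covariance $\nu|\nabla f(G_\theta)|^2I$. By (T2), $\mathbb P(|\nabla f(G)|\le s)\lesssim s^{1/(d-1)}$. Therefore
$$\mathbb P\big(|\nabla q(\theta)|\le\eta,\ |\nabla f(G_\theta)|>\eta'\big)\lesssim(\eta/\eta')^2(\eta')^{1/(d-1)}.\tag{4.2}$$
Take $\eta=r/\lambda$ and $\eta'=(r/\delta)^2\lambda^{d-1}\prec\lambda^{d-1}$. We obtain
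$$\Delta(J)\lesssim\lambda+\mathbb E\sup_{u\in J}\mathbb P_\theta\big(|q-u|\le r,\ |\nabla f(G_\theta)|\le\eta'\big).\tag{4.3}$$

In case (TV) we also have, for $Z\in\{X,G\}$ and $|w|\le\delta$,
$$d_{\rm TV}(f(Z)+w,f(Z))\lesssim\lambda.\tag{4.4}$$
Indeed, by (T4) and (4.1), the left side is $\lesssim\lambda+\mathbb E\,\mathbb P_\theta(|\nabla_\theta f(Z_\theta)|\le\lambda^{d-1})$. By the $C^1$ coupling, the last term is at most $\delta+\mathbb P(|\nabla q(0)|\le2\lambda^{d-1})$. This is $O(\lambda)$ by (T2) and (4.2), applied with both thresholds equal to $2\lambda^{d-1}$.

### Step 2. The polynomial is nearly a $d$-th power

By (4.3) and our assumption, $\mathbb P(|\nabla f(G)|\le\eta')\ge2\lambda$. Apply (T3) to $\nabla f,\dots,\nabla^{d-2}f$ with $s=\lambda/\log^2\lambda$. This gives an event $\mathcal E$ of probability at least $\lambda$, and a number $H_0\prec1$, such that
$$|\nabla^kf(G)|\le H_0\lambda^{d-k}\quad\text{on }\mathcal E,\qquad1\le k\le d-1.\tag{4.5}$$

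Let $f_k$ be the homogeneous parts of $f$. The tensor $\nabla^kf(G)$ differs from the constant $\nabla^kf_k$ by a random variable that is $\prec\sum_{j>k}\|f_j\|$. So (4.5) gives $\|f_k\|\prec\lambda+\sum_{j>k}\|f_j\|$ for $1\le k<d$. Since $\operatorname{Var}f=1$, it follows that $1\prec\|f_d\|$.

Write $\nabla^{d-1}f(x)=Tx+c$, where $|T|\asymp\|f_d\|$. The function $|Tx+c|$ is $\|T\|_{\rm op}$-Lipschitz and has $L^2$ norm at least $|T|$. By (4.5) and Gaussian concentration, $|T|\lesssim\|T\|_{\rm op}\sqrt{\log(1/\lambda)}$. Thus $1\prec\|T\|_{\rm op}$.

Let $e_0$ be a top right singular vector of $T$. The component of $TG+c$ along $Te_0$ is independent of the remaining components. It has size at most $H_0\lambda$ with probability $\prec\lambda$. So the remaining components have size at most $H_0\lambda$ with probability at least $\delta^{o(1)}$. By (T2),
$$|T(I-e_0\otimes e_0)|\prec\lambda.$$
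The tensor $\nabla^df$ is symmetric, so this estimate holds in each of its $d$ slots. Projecting all slots onto $e_0$ shows that $1\prec|f_d(e_0)|$.

Now let $e$ maximize $|f_d|$ on the unit sphere, and put $b=f_d(e)$. Then $\nabla f_d(e)=db\,e$ and $|\partial_if_d(e)|\le\delta$. Thus
$$1\prec|b|\le1,\qquad|b|\,\|e\|_\infty\le\delta.\tag{4.6}$$
Moreover, $\partial_e^{d-1}f=d!\,bL$, where $L(x)=\langle e,x\rangle-a$ for some $a\in\mathbb R$. Taylor's formula in the direction $e$ gives
$$f=bL^d+\sum_{k=0}^{d-2}L^kg_k,\qquad g_k(x)=\frac1{k!}(\partial_e^kf)(x-L(x)e),\qquad\partial_eg_k=0.\tag{4.7}$$

On $\mathcal E$, (4.5) and Taylor's formula give $|L|\le\delta^{-o(1)}\lambda$ and $|g_k|\le\delta^{-o(1)}\lambda^{d-k}$ for $1\le k\le d-2$. The variable $L(G)$ is independent of the $g_k(G)$. So the bounds on the $g_k$ hold with probability at least $\delta^{o(1)}$, and (T2) yields
$$\|g_k\|\prec\lambda^{d-k}.\tag{4.8}$$
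Also $\Lambda:=1+|a|\prec1$, because $\mathbb P(|L(G)|\le1)\ge\lambda$.

Next we establish (4.8) for $k=0$. By (4.7) and (4.8), outside an event of probability $O(\delta)$, the inequality $|\partial_ef|\le\eta'$ implies $|L|\le l$ and $|f-g_0|\le r'$, for some $l\prec\lambda$ and $r'\prec\delta$. Let $\sigma$ be the standard deviation of $g_0(G)$. If $\sigma>0$, then (4.3) and Lemma 4.1 give
$$\Delta(\mathbb R)\lesssim\lambda+l\big((r+r')/\sigma\big)^{1/(2d)}.$$
Hence $\sigma\prec\delta$. Subtract a constant from $f$ so that $\mathbb Eg_0(G)=0$. Then (4.8) holds for $k=0$ as well.

Using (4.3) once more, we find $H$ with $1\le H\prec1$ such that
$$\Delta(\{|u|>H\delta\})\lesssim\lambda.\tag{4.9}$$
Finally, (4.7), (4.8) and $\operatorname{Var}f=1$ imply
$$|b|\gtrsim\Lambda^{-d}.\tag{4.10}$$

### Step 3. Reduction to smooth test functions

It suffices to prove
$$|\mathbb Eh(f(X)/\delta)-\mathbb Eh(f(G)/\delta)|\lesssim\lambda\tag{4.11}$$
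for smooth $h$ with $|h|+|h'|+|h''|\lesssim1$ and $\operatorname{supp}h'\subset[-3H,3H]$. In case (K) we may also assume that $h$ is monotone.

In case (K), use (4.9) and sandwich each remaining indicator between two smooth steps of width one. By (T2) this costs $O(\lambda)$. In case (TV), mollify a bounded test function using (4.4), and then cut it off using (4.9).

### Step 4. A model valid for both inputs

The $g_k$ need not be multilinear. Let $\widehat g$ denote the orthogonal projection of a polynomial $g$ onto multilinear polynomials in Gaussian space. Let $g_{i,j}$ be the coefficient of the monic Hermite polynomial $H_j(x_i)$ in $g$. The Hermite recurrences give
$$\widehat{Lg}-L\widehat g=\sum_ie_i\big[(1-x_i^2)\widehat{g_{i,1}}+2x_i\widehat{g_{i,2}}\big],\qquad\widehat{\partial_eg}-\partial_e\widehat g=2\sum_ie_ix_i\widehat{g_{i,2}}.$$

Let $Z\in\{X,G\}$. At $x=Z$, both right sides are multilinear in the centered vectors $(Z_i,Z_i^2-1)$. By (T1), their $L^p$ norms are $\lesssim_p\|e\|_\infty\|g\|$. Therefore, at $x=Z$,
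$$\widehat{L^kg_k}-L^k\widehat g_k\prec\delta\lambda^{d-k},\qquad\partial_e\widehat g_k\prec\delta\lambda^{d-k}.\tag{4.12}$$

Put $p_j=\sum_ie_i^jx_i^j$ and $\beta=\sum_ie_i^3\mathbb EZ_i^3$. As formal power series in $z$,
$$\widehat{\exp(zL)}=\exp(z^2/2-za)\prod_i(1+ze_ix_i)=\exp\Big(zL-\frac{z^2}2(p_2-1)+\frac{z^3}3p_3-\cdots\Big).\tag{4.13}$$
At $x=Z$, the quantities $p_2-1$ and $\beta$ have $L^p$ norms $\lesssim_p\|e\|_\infty$. The quantities $p_3-\beta$ and $p_j$, $j\ge4$, have $L^p$ norms $\lesssim_p\|e\|_\infty^2$. Thus
$$\widehat{L^d}-\Big(L^d-\binom d2L^{d-2}(p_2-1)+2\binom d3L^{d-3}\beta\Big)\prec\delta^2,$$
where the last term in parentheses is absent if $d=2$.

Define
$$y_k=\lambda^{k-d}\widehat g_k\quad(0\le k\le d-2),\qquad Q(v,y)=bv^d+\sum_{k=0}^{d-2}y_kv^k.$$
Let $y^*$ be obtained from $y$ by adding to $y_0$ the correction
$$c_Z=\begin{cases}-b(p_2-1-\beta L)/\delta,&d=2,\\2b\beta/\delta,&d=3,\\0,&d\ge4.\end{cases}$$
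By (4.6), $\|c_Z(Z)\|_p\lesssim_p\Lambda$, so $y^*(Z)\prec1$. Since $f=\widehat f$, the preceding estimates show that, with $v=L(Z)/\lambda$,
$$|f(Z)/\delta-Q(v,y^*(Z))|\le U(1+|v|)^{d-1},\qquad U\prec\lambda.$$

Choose $V_0$ with $1\le V_0\prec1$ so that $|y^*(Z)|\le V_0$, $|y(G)|\le V_0$ and $U\le\lambda V_0$ outside an event of probability $O(\delta)$. Then choose $V$ with $1\le V\prec1$ so that
$$|Q(v,y)-bv^d|+\lambda V_0(1+|v|)^{d-1}+3H<|bv^d|\qquad(|v|\ge V,\ |y|\le2V_0).$$
For such $v$, the relevant values of $h$ depend only on the sign of $bv^d$. The Berry–Esseen theorem gives $\mathbb P(|L(Z)|\le\lambda V)\prec\lambda$. Hence
$$\mathbb Eh(f(Z)/\delta)-\mathbb Eh\big(Q(L(Z)/\lambda,y^*(Z))\big)\prec\lambda^2.\tag{4.14}$$

### Step 5. Making the linear form independent

We use Stein's method to replace $W=\langle e,Z\rangle$ in (4.14) by an independent standard Gaussian variable $N$. Let $\chi$ be a smooth cutoff equal to $1$ on $\{|y|\le V_0\}$ and supported in $\{|y|\le2V_0\}$. Set
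$$\Phi(w,y)=\chi(y)\,h\big(Q((w-a)/\lambda,y)\big).$$
Let $\psi$ be the bounded solution of $\partial_w\psi-w\psi=\Phi(w,y)-\mathbb E\Phi(N,y)$.

The standard bound $|\psi|+|\partial_w\psi|\lesssim\|\Phi\|_\infty$ [CGS, Lemma 2.4] also applies to derivatives in $y$. So all derivatives of $\psi$ of order at most two, other than $\partial_w^2\psi$, are uniformly $\prec1$. Differentiating the equation gives
$$|\partial_w^2\psi|\le\delta^{-o(1)}\big(1+|w|+\lambda^{-1}\mathbf 1_{\{|w-a|\le\lambda V\}}\big).\tag{4.15}$$

Let $\Delta_i$ denote the value of a function at $Z$ minus its value after $Z_i$ is replaced by an independent copy $Z_i'$. Then
$$\mathbb E[W\psi(W,y^*)]=\tfrac12\sum_ie_i\,\mathbb E[(Z_i-Z_i')\Delta_i\psi(W,y^*)].$$
Expand $\Delta_i\psi$ to first order at $(W,y^*)$, with integral remainder, and average over the $Z_i'$. There are three kinds of terms.

*The coefficient of $\partial_w\psi$* is $1+(p_2-1)/2$, and $p_2-1\prec\delta$.

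*The coefficient of $\partial_{y_k}\psi$*, apart from the contribution of $c_Z$, is
$$\partial_ey_k+\tfrac12\sum_ie_i(Z_i^2-1)\partial_iy_k\prec\delta,$$
by (4.12) and (T1). The correction $c_Z$ contributes only when $d=2$. Its contribution is a sum of independent terms with $L^p$ norms $\lesssim_pe_i^2$. Their total mean is $\operatorname{Cov}(W,c_Z)=0$. So this contribution is also $\prec\delta$.

*The remainder* has expectation $\prec\|e\|_\infty\prec\delta$. This follows from
$$\sum_i\big(\|\Delta_iW\|_p^2+\|\Delta_iy^*\|_p^2\big)\prec1,$$
once the last term of (4.15) is controlled. For that term, condition on $Z_i,Z_i'$ and apply Berry–Esseen to $W-e_iZ_i$. The indicator then has expectation $\prec\lambda$, which cancels the factor $\lambda^{-1}$.

We conclude that $\mathbb E\Phi(W,y^*)-\mathbb E\Phi(N,y^*)\prec\delta$.

Let $\varphi$ be the standard Gaussian density. For $|v|\le V$ we have $|\varphi(a+\lambda v)-\varphi(a)|\le\lambda V$. Together with (4.14), this gives
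$$\mathbb Eh(f(Z)/\delta)-\mathbb Eh\big(Q((N-a)/\lambda,y(G))\big)=\lambda\varphi(a)I_Z+o(\lambda),\tag{4.16}$$
where $N$ is independent of $G$ and
$$I_Z=\int_{-V}^V\big[\mathbb Eh(Q(v,y^*(Z)))-\mathbb Eh(Q(v,y(G)))\big]\,dv.$$

The second expectation on the left of (4.16) does not depend on $Z$. Since $\Lambda^C\varphi(a)$ is bounded for every fixed $C$, it remains to prove
$$|I_Z|\lesssim\Lambda^C.\tag{4.17}$$

### Step 6. The second application of Theorem B

Differentiating the definition of $g_k$ gives
$$\partial_ig_k=\frac1{k!}(\partial_e^k\partial_if)(x-Le)-(k+1)e_ig_{k+1},\qquad g_{d-1}=0.$$
Restricting a polynomial of degree at most $d$ to the hyperplane $L=0$ increases its Gaussian $L^2$ norm by a factor at most $C\Lambda^d$. This follows by expanding it in Hermite polynomials of $\langle e,x\rangle$. The second term has norm $o(\delta)$, by (4.6) and (4.8). Hence $\|\partial_ig_k\|\lesssim\Lambda^d\delta$, and so $(\operatorname{Inf}_iy_k)^{1/2}\lesssim\Lambda^d\lambda^k$.

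Put
$$\rho=\max\Big(1,\max_k\|y_k\|^{1/(d-k)}\Big)\prec1.$$
Since $\rho\lambda\le1$, the vector $(\rho^ky_k)_k$ has influences $\lesssim\Lambda^{2d}$. Its $L^2$ norm is $\lesssim\rho^d$. For $Z=X$, couple this vector using (3.6). For $Z=G$, use the trivial coupling. In case (TV) we couple the whole functions of $\theta$. In case (K), omit $\theta$ in what follows. Define
$$D=1+\sup_\theta\sum_k\rho^k|y_k^*(Z_\theta)-y_k(G_\theta)|,\qquad B=\frac{C_2}{|b|}\Big(D+\sup_\theta\sum_k\rho^{k-d}|y_k(G_\theta)|\Big),$$
where $C_2=C_2(d)$ is large. All norms on trigonometric polynomials of bounded degree are equivalent. Thus, for any prescribed $\varepsilon>0$, (3.6) and (4.10) let us arrange
$$\|B\|_{2d}\lesssim\Lambda^{2d}\rho^\varepsilon.\tag{4.18}$$
The loss is now a small power of $\rho$. We will recover a fixed power of $\rho$ by anticoncentration.

Fix $\theta$ and $u$. Put $P_0(v)=Q(v,y(G_\theta))$, $P_1(v)=Q(v,y^*(Z_\theta))$ and $P_s=(1-s)P_0+sP_1$. Let $S_{u,\theta}$ be the set of $v$ for which exactly one of $P_0(v)\le u$ and $P_1(v)\le u$ holds.

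For $|v|\ge\rho B$, the definition of $B$ gives
$$|\partial_vP_s|\ge|b||v|^{d-1}\ge D(|v|/\rho)^{d-2}\ge|\partial_sP_s|.$$
Every point of $S_{u,\theta}$ solves $P_s(v)=u$ for some $s\in[0,1]$. So $S_{u,\theta}$ meets each of these two half-lines in a set of diameter at most one.

For $v\in S_{u,\theta}$ with $|v|\le\rho B$, we have $|P_0(v)-u|\le DB^{d-2}\le|b|B^d$. Let $z_*$ be the largest modulus of a complex root of $P_0-u$. The roots sum to zero, so their diameter is at least $z_*$. If $w$ is the distance from $v$ to the nearest root, it follows that
$$|P_0(v)-u|\ge|b|\max\big(w^d,\tfrac12z_*w^{d-1}\big).$$
Consequently,
$$\operatorname{Leb}(S_{u,\theta})\lesssim1+B^d(1+z_*)^{-1/(d-1)}.\tag{4.19}$$

If $\rho>1$, choose $k$ with $\|y_k\|=\rho^{d-k}$. By Vieta's formulas and $d-k\ge2$, the inequality $z_*\le\sqrt\rho$ implies
$$|y_k(G_\theta)-u\mathbf 1_{\{k=0\}}|\lesssim\|y_k\|/\rho.$$
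Apply (T2) if $k\ge1$. If $k=0$, apply Lemma 4.1, recalling that $y_0$ is centered. In either case,
$$\mathbb E\sup_u\mathbb E_\theta(1+z_*)^{-1/(d-1)}\lesssim\rho^{-1/(2d)}.\tag{4.20}$$
This is trivial if $\rho=1$. In case (K), (T2) gives the same bound for $\sup_u\mathbb E(1+z_*)^{-1/(d-1)}$.

In case (TV), (T4) gives
$$|I_Z|\lesssim\mathbb E\sup_u\mathbb E_\theta\operatorname{Leb}(S_{u,\theta}).$$
In case (K), monotonicity of $h$ gives $|I_Z|\lesssim\sup_u\mathbb E\operatorname{Leb}(S_u)$. In both cases, (4.18)–(4.20) and Cauchy–Schwarz yield
$$|I_Z|\lesssim1+\Lambda^{2d^2}\rho^{\,d\varepsilon-1/(4d)}.$$

Take $\varepsilon=1/(4d^2)$. This proves (4.17), hence (4.11), and hence $\Delta(\mathbb R)\lesssim\lambda$. That contradicts the choice of the sequence, and Theorem A follows. ∎

## 5. Optimality

**Proposition 5.1.** Let $d\ge2$, and let the $X_i$ be i.i.d. with a non-Gaussian law having mean zero, variance one and finite moments. There is $c>0$ such that, for every small $\delta>0$, some multilinear $f$ of degree $d$, with variance one and influences at most $\delta^2$, satisfies
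$$d_{\rm TV}(f(X),f(G))\ge d_{\rm Kol}(f(X),f(G))\ge c\delta^{1/d}.$$

**Proof.** The idea of perturbing a $d$-th power goes back to [MOO]. Put $W_n=n^{-1/2}\sum_{i=1}^nx_i$ and $f_n=\widehat{W_n^d}+\delta x_0$. For large $n$, all influences are at most $\delta^2$, and the variance lies between $1$ and a constant depending on $d$. By (4.13) and the central limit theorem,
$$f_n(X)\Rightarrow N^d+\delta X_0,\qquad f_n(G)\Rightarrow N^d+\delta G_0,$$
where $N$ is an independent standard Gaussian variable.

By stationary phase, $\mathbb Ee^{itN^d}\sim c_dt^{-1/d}$ as $t\to+\infty$, where $c_d=(2\pi)^{-1/2}\int_{\mathbb R}e^{iv^d}dv\ne0$. Since $X_0$ is not Gaussian, we can choose $\chi\in C_c^\infty(0,\infty)$ with
$$c':=\int\chi(s)s^{-1/d}\big(\mathbb Ee^{isX_0}-e^{-s^2/2}\big)\,ds\ne0.$$
The Schwartz function $h(y)=\int\chi(s)e^{isy}ds$ then satisfies
$$\lim_{n\to\infty}\big[\mathbb Eh(f_n(X)/\delta)-\mathbb Eh(f_n(G)/\delta)\big]=(c_dc'+o(1))\,\delta^{1/d}\qquad(\delta\to0).$$
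The expression in brackets has modulus at most $\|h'\|_{L^1}\,d_{\rm Kol}(f_n(X),f_n(G))$. Take $n$ large and normalize the variance. ∎
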